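\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dVol}{\mathrm{dVol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{Equidistributed eigenfunctions of generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a $\mathcal C^\infty$-generic metric on a closed manifold has a sequence of Laplace eigenfunctions which equidistributes, whether or not its geodesic flow is ergodic. Equidistribution holds down to any prescribed scale $\lambda^{-o(1)}$. On a generic surface with conjugate points, in particular on a generic sphere or torus, the sequence also equidistributes in phase space. The proof adapts an argument of Macbeth for conformal classes attaining the Yamabe invariant.
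\end{abstract}

\maketitle

\section{Introduction}

\subsection{The result}

Half a century ago, Shnirelman \cite{shn} discovered that ergodicity of the geodesic flow forces Laplace eigenfunctions to spread out evenly. Let $(M,g)$ be a closed connected Riemannian $n$-manifold. By an \emph{eigenfunction} we mean a real solution of
\[
-\Delta_g u=\lambda u,\qquad \int_M u^2\,\dVol_g=1.
\]
A sequence $(u_j)$ of eigenfunctions, with eigenvalues tending to infinity, \emph{equidistributes} if the discrepancy
\[
D(g,u):=\sup_{\operatorname{Lip}_g(f)\le 1}\left|\int_M fu^2\,\dVol_g-\frac1{\Vol(M,g)}\int_M f\,\dVol_g\right|
\]
tends to zero along it. It \emph{equidistributes in phase space} if, for every classical pseudodifferential operator $P$ of order zero, $\langle Pu_j,u_j\rangle$ tends to the mean of the principal symbol of $P$ for the Liouville measure. The theorem of Shnirelman, Zelditch \cite{zel87} and Colin de Verdi\`ere \cite{cdv} says that, if the flow is ergodic, every eigenbasis has a subsequence of density one which equidistributes in phase space; see \cite{dya} for a survey.

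In this paper we obtain equidistribution with no hypothesis on the flow. A property of metrics is \emph{generic} if it holds on a countable intersection of open dense sets in the $\mathcal C^\infty$ topology. A \emph{gauge} is a continuous function $\rho:(0,\infty)\to(0,\infty)$ such that, as $\lambda\to\infty$, we have $\rho(\lambda)\to0$ and $\lambda^\eps\rho(\lambda)\to\infty$ for every $\eps>0$. An example is $\rho(\lambda)=\exp(-\sqrt{\log(1+\lambda)})$.

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $n\ge2$, and $\rho$ a gauge. A generic metric $g$ on $M$ has eigenfunctions $u_j$, with simple eigenvalues $\mu_j\to\infty$, such that
\[
D(g,u_j)<\rho(\mu_j).
\]
In particular $(u_j)$ equidistributes.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item Because the $\mu_j$ are simple, the $u_j$ occur, up to unimodular factors, in every orthonormal eigenbasis.
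\item The generic set depends on $\rho$. We make no claim about the density of $(\mu_j)$ in the spectrum.
\end{enumerate}
\end{remarks}

\begin{corollary}\label{balls}
Let $r$ be a gauge. A generic metric on $M$ has eigenfunctions $u_j$, with eigenvalues $\mu_j\to\infty$, such that, uniformly over all balls $B$ of radius $r(\mu_j)$,
\[
\int_Bu_j^2\,\dVol_g=(1+o(1))\frac{\Vol(B)}{\Vol(M)}.
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $\rho=r^{n+2}$. For fixed small $\theta$, the indicator of $B$ lies between two functions with Lipschitz constant $(\theta r)^{-1}$ whose integrals differ by $O(\theta r^n)$. Testing against these costs $O(r^{n+1}/\theta)=o(r^n)$. Now let $\theta\to0$.
\end{proof}

On surfaces we can pass to phase space.

\begin{theorem}\label{surface}
Let $M$ be a closed connected surface. The following holds for a generic metric $g$ on $M$: if $g$ has conjugate points, or if its geodesic flow has positive entropy for the Liouville measure, then $g$ has a sequence of eigenfunctions which equidistributes in phase space.

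In particular such a sequence exists for a generic metric on the sphere, the projective plane, the torus and the Klein bottle.
\end{theorem}

These theorems answer a basic question left open by quantum ergodicity.

\begin{question}\label{q}
Does a typical metric have an equidistributing sequence of eigenfunctions, even if its geodesic flow is not ergodic?
\end{question}

The existence of such a sequence is the ``weak quantum ergodicity on the base'' taken as a hypothesis in \cite{ptz}. The question cannot be reduced to the ergodic case, since by KAM theory every $M$ carries an open set of metrics with non-ergodic flow. For an arbitrary metric, the local Weyl law gives equidistribution only after averaging over the spectrum. The earlier results on individual eigenfunctions of non-ergodic systems that we know of are of three kinds:
\begin{itemize}
\item equidistribution in special geometries, such as flat tori, random eigenbases of the round sphere \cite{zel92}, and rational polygons \cite{mr};
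\item descriptions of typical eigenfunctions on an ergodic part of phase space, which leave undetermined the mass carried by that part \cite{riv,gal};
\item concentration results, such as scarring on KAM tori for almost every member of a family \cite{gh}.
\end{itemize}
Corollary \ref{balls} says something even in negative curvature. There the results of Han \cite{han} and Hezari and Rivi\`ere \cite{hr} apply to every metric and to a subsequence of density one, but stop at radii $(\log\lambda)^{-c}$.

Theorem \ref{surface} also bears on Percival's conjecture \cite{per}, which predicts that in a mixed system the eigenfunctions, apart from a set of density zero, concentrate either on the regular or on the chaotic part of phase space. A generic surface with an elliptic closed geodesic has conjugate points, and has invariant tori filling a set of positive measure. By Theorem \ref{surface}, infinitely many of its eigenfunctions nevertheless ignore every decomposition of phase space into invariant sets. That true eigenfunctions may mix distinct quasimodes was pointed out by Arnold \cite{arn}, and states spreading over both regular and chaotic regions were observed numerically in \cite{hkos}.

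Two cases of the phase-space problem remain unsettled here. One is dimension $n\ge3$. The other is that of surfaces of negative Euler characteristic with no conjugate points and zero Liouville entropy. We know of no such surface, and by \cite{rug} they could only form a nowhere dense set in the $\mathcal C^2$ topology.

\subsection{The technique}

Our starting point is Macbeth's study \cite{mac} of conformal classes attaining the Yamabe invariant, which builds on work of Nadirashvili \cite{nad} and of Fraser and Schoen \cite{fs}. She freezes the volume density and varies the conformal class, so that the derivative of the functional is a trace-free tensor. At an extremal class, compactness and the Hahn--Banach theorem give a measure on the set of minimizers for which this tensor has mean zero.

For an eigenvalue, the corresponding tensor is the trace-free part of $du\otimes du$. Weyl's law says that, for large $p$, \emph{every} metric is almost extremal for the $p$-th eigenvalue among metrics with the same density. One therefore expects, at some nearby metric, a measure on an eigenspace for which this tensor has small mean. Weyl laws and the Baire theorem are combined in a similar way by Irie, Marques, Neves and Song \cite{imn,mns}, who obtain density, and equidistribution on average, of minimal hypersurfaces.

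An average is not enough for Question \ref{q}; we need the measure to be a point mass. We arrange this by letting the conformal class and the function vary together, and replacing the separation argument by Morse theory. With $d$ parameters for the metric, a critical point of index $p$ gives an eigenfunction whose position in the spectrum is at least $p-d$, and Weyl's law does not notice the loss. (A similar count occurs in the topology of systems of quadratic inequalities \cite{al}.) A Bianchi-type identity then converts smallness of the trace-free tensor into equidistribution.

The passage to phase space uses the Fourier analysis of Guillemin and Kazhdan \cite{gk}. The multiplicative structure and the wave front sets of fibrewise holomorphic invariant distributions, on which we also rely, are studied by Bohr, Lefeuvre and Paternain \cite{blp}.

\subsection{Outline}

Section \ref{prelim} contains three lemmas on eigenvalues and eigenfunctions. The Morse-theoretic step is Proposition \ref{el}, in Section \ref{sect-el}. Theorem \ref{main} is proved in Section \ref{sect-baire}, and Theorem \ref{surface} in Section \ref{sect-surface}.

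\section{Preliminaries}\label{prelim}

We write $0=\lambda_0(g)<\lambda_1(g)\le\cdots$ for the eigenvalues of $-\Delta_g$, and omit the volume density from integrals over $M$.

\subsection{A uniform Weyl law}

The following is Courant's bracketing argument, with attention paid to the dependence on the metric. Put $a=1/(3n^2)$.

\begin{lemma}\label{weyl}
Suppose given $g$ and $K\ge1$. There exist $c,C,k_0>0$ such that, for each smooth metric $g'$ with
\[
\dVol_{g'}=\dVol_g,\qquad K^{-1}g\le g'\le Kg,\qquad |\nabla^gg'|_g\le K,
\]
and each $k\ge k_0$, we have $|\lambda_k(g')/(ck^{2/n})-1|\le Ck^{-a}$.
\end{lemma}

\begin{proof}
Let $N(\lambda)$ count the eigenvalues of $g'$ which are at most $\lambda$, and let $N_0(\lambda)=(2\pi)^{-n}|B^n|\Vol(M,g)\lambda^{n/2}$. For large $\lambda$ set $h=\lambda^{-1/6}$ and $\theta=h^{1/n}$. It suffices to show that $N=(1+O(\theta))N_0$, uniformly in $g'$.

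Fix a triangulation of $M$, each simplex of which lies in a chart. Call a cube of the coordinate grid of side $h$ a \emph{cell} if it lies inside the corresponding simplex. On each cell freeze the coefficients of $g'$; this changes $g'$ by a factor $1+O(h)$. Take a grid of side $h^2$ which is orthogonal for the frozen metric, and call its cubes \emph{good} if they lie in the cell. The rest of $M$ has volume $O(h)$, and is covered with bounded overlap by $O(h^{1-2n})$ coordinate cubes of side $h^2$, which we call \emph{bad}.

Since $h^2\sqrt\lambda=h^{-1}$, the Dirichlet and Neumann counting functions of a flat cube of side $h^2$ obey Weyl's law with relative error $O(h)$ at all energies above $\lambda/2$. Dirichlet bracketing on the good cubes gives $N\ge(1-O(h))N_0$.

For the upper bound, let $v$ be orthogonal on each good cube to the flat Neumann modes of energy at most $(1+\theta)\lambda$, and on each bad cube to those of energy at most $C_1\lambda/\theta$. If the constant $C_1$ is large enough,
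\[
\lambda\int_Mv^2\le\left(\frac{1+O(h)}{1+\theta}+\frac\theta4\right)\int_M|dv|_{g'}^2 .
\]
The bracket is less than $1$ for large $\lambda$. So $N(\lambda)$ is at most the number of conditions imposed, which is $(1+O(\theta)+O(h\theta^{-n/2}))N_0=(1+O(\theta))N_0$.
\end{proof}

\subsection{A Bianchi-type identity}

\begin{lemma}\label{bianchi}
Let $u$ be an eigenfunction of $g$ with eigenvalue $\lambda$. Let $f=\Delta_g\varphi$, with $\varphi$ smooth, and let $S$ be the trace-free Hessian of $\varphi$. Then
\[
\lambda\int_Mfu^2=-n\int_MS(\nabla u,\nabla u)+\frac{n-2}4\int_Mu^2\Delta_gf .
\]
\end{lemma}

\begin{proof}
We have $|du|^2=\lambda u^2+\frac12\Delta_g(u^2)$, and so the tensor $du\otimes du-\frac14\Delta_g(u^2)g$ is divergence-free. Pair it with $\nabla^2\varphi=S+\frac1nfg$ and integrate by parts.
\end{proof}

\subsection{Splitting an eigenvalue}

Generic metrics have simple spectrum \cite{uhl}. We need to split an eigenvalue while retaining a chosen eigenfunction.

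\begin{lemma}\label{split}
Let $u$ be an eigenfunction of $g$ with eigenvalue $\lambda>0$. There exist metrics $g_i\to g$ in $\mathcal C^\infty$, with simple eigenvalues tending to $\lambda$ and corresponding eigenfunctions tending to $u$ in $L^2$.
\end{lemma}

\begin{proof}
Let $E$ be the eigenspace; we may assume $\dim E\ge2$. For $w\in\mathcal C^\infty(M)$ define a symmetric operator $q_w$ on $E$ by $\langle q_wv,v'\rangle=\int_Mwvv'$, and let $L$ be the space of all the $q_w$.

For each unit vector $v\in E$, the map $L\to E$, $q\mapsto qv$, is onto. Indeed, if $v'$ is orthogonal to its image then $vv'\equiv0$, so $v'=0$ by unique continuation. Hence
\[
\mathcal I=\{(q,v)\in L\times E:\ \|v\|=1,\ qv=0\}
\]
is a real-analytic vector bundle over the unit sphere of $E$, and is connected. On $\mathcal I$, the analytic function $\det(q+v\otimes v)$ is nonzero exactly when $\ker q=\R v$.

This function does not vanish identically. To see this, let $e\in E$ be a unit vector proportional to the vector representing evaluation at a point where $u\ne0$. Then $L$ contains $\mathrm{Id}=q_1$, and, being closed, also $e\otimes e$; take $(q,v)=(\mathrm{Id}-e\otimes e,e)$. It follows that the function is nonzero on a dense subset of $\mathcal I$. Thus there are unit vectors $v$ arbitrarily near $u$ such that $\ker q_w=\R v$ for some $w$.

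Given such $v$ and $w$, solve $\frac{n-2}2\Delta_g\varphi-2\lambda\varphi=w$, and put $g_s=e^{2s\varphi}g$. By Rellich's theorem \cite[Chapter VII]{kato}, the spectrum of $g_s$ near $\lambda$ consists of analytic branches with analytic eigenfunctions. At $s=0$ these eigenfunctions diagonalize the form
\[
(v_1,v_2)\mapsto\int_M\varphi\big[(n-2)\langle dv_1,dv_2\rangle-n\lambda v_1v_2\big]=\langle q_wv_1,v_2\rangle,
\]
whose eigenvalues are the slopes of the branches. So exactly one branch has slope zero. It is simple for small $s\ne0$, and its eigenfunction tends to $\pm v$ as $s\to0$.
\end{proof}

\section{An Euler--Lagrange equation for a single eigenfunction}\label{sect-el}

Fix a metric $g$ and smooth, $g$-symmetric, trace-free endomorphisms $A_1,\dots,A_d$ of $T^*M$. For $t\in\R^d$ put $A_t=\sum t_iA_i$, and define a metric $g_t$ by $|\xi|_{g_t}^2=\langle e^{A_t}\xi,\xi\rangle_g$. All the $g_t$ have the same volume density as $g$. Their Dirichlet forms are
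\[
Q_t(u)=\int_M\langle e^{A_t}du,du\rangle_g .
\]

\begin{proposition}\label{el}
For each integer $p>d$ there exist $t\in\R^d$, and an eigenfunction $u$ of $g_t$ with eigenvalue $\lambda$, such that
\begin{gather}
\lambda_{p-d}(g_t)\le\lambda\le(1-|t|^2)\,\lambda_p(g),\label{el1}\\
\frac{\partial Q_t}{\partial t_i}(u)=-2\lambda_p(g)\,t_i,\qquad 1\le i\le d.\label{el2}
\end{gather}
\end{proposition}

\begin{proof}
Fix an eigenbasis of $g$, and let $V_N$ be the span of its first $N+1$ elements. For $N\ge p$ define a smooth, proper, nonnegative function on $\R^d\times\mathbb P(V_N)$ by
\[
F(t,[u])=\frac{Q_t(u)}{\lambda_p(g)\|u\|_{L^2}^2}+|t|^2 .
\]
We have $F\le1$ on $\{0\}\times\mathbb P(V_p)$, and this cycle is nonzero in $H_p(\R^d\times\mathbb P(V_N);\mathbb Z/2)$.

Let $F_\eps$ be a Morse function within $\eps$ of $F$ in $\mathcal C^2$. Its sublevel set at a regular value in $(1+\eps,1+2\eps)$ is compact and contains the cycle. This set therefore has nontrivial $p$-th homology, and contains a critical point of index $p$. Letting $\eps\to0$, we obtain a critical point $(t^N,[u_N])$ of $F$, with $F\le1$, at which the Hessian is nonpositive on a subspace of dimension $p$. Normalize $\|u_N\|_{L^2}=1$ and put $\kappa_N=Q_{t^N}(u_N)$.

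Criticality in $t$ is the equation \eqref{el2} for $(t^N,u_N)$. Criticality in $[u]$ says that
\begin{equation}\label{galerkin}
Q_{t^N}(u_N,v)=\kappa_N\int_Mu_Nv\qquad\text{for all }v\in V_N .
\end{equation}
The nonpositive subspace meets the tangent space $u_N^\perp$ of $\mathbb P(V_N)$ in dimension at least $p-d$. On $u_N^\perp$ the Hessian is a positive multiple of $Q_{t^N}(v)-\kappa_N\|v\|^2_{L^2}$. Adjoining $u_N$ and using \eqref{galerkin}, we find a space of dimension at least $p-d+1$ on which this form is nonpositive. By the min-max principle, and since $F\le1$,
\[
\lambda_{p-d}(g_{t^N})\le\kappa_N\le(1-|t^N|^2)\lambda_p(g).
\]

In particular $|t^N|\le1$, and $(u_N)$ is bounded in $H^1$. Along a subsequence, $t^N\to t$, $\kappa_N\to\lambda$, and $u_N\to u$ weakly in $H^1$ and strongly in $L^2$. Since $\bigcup V_N$ is dense in $H^1$, \eqref{galerkin} shows that $u$ is an eigenfunction of $g_t$ with eigenvalue $\lambda$. Moreover $Q_t(u_N)\to\lambda=Q_t(u)$, so the convergence is strong in $H^1$. Hence \eqref{el1} and \eqref{el2} hold in the limit.
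\end{proof}

\section{Baire category argument}\label{sect-baire}

\subsection{Density}

\begin{proposition}\label{dense}
Suppose given a metric $g$ and an integer $m\ge3$. There exist $\gamma,C>0$, smooth metrics $g^{(p)}\to g$ in $\mathcal C^m$, and eigenfunctions $u^{(p)}$ of $g^{(p)}$ with eigenvalues $\lambda^{(p)}\to\infty$, such that
\[
D(g^{(p)},u^{(p)})\le C(\lambda^{(p)})^{-\gamma}.
\]
\end{proposition}

\begin{proof}
Constants in this proof depend only on $g$ and $m$. Let $p$ be large, and put
\[
s=\frac a{4(m+n+2)},\qquad \ell=p^{-s}.
\]
Take a partition of unity $(\chi_j)$ with $O(\ell^{-n})$ members, whose supports have diameter at most $\ell$ and bounded overlap, and with $\|\chi_j\|_{\mathcal C^k}\le C\ell^{-k}$ for $k\le m$. Fix a finite atlas of orthonormal frames for the bundle of trace-free symmetric endomorphisms, and choose from it a frame $(E_{jk})_k$ near the support of each $\chi_j$. Let the $A_i$ be the fields $\ell\chi_jE_{jk}$. Then $d\le C\ell^{-n}\le\sqrt p$, and
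\begin{equation}\label{size}
\|A_t\|_{\mathcal C^k}\le C\ell^{1-k}|t|,\qquad 0\le k\le m.
\end{equation}

Let $t,u,\lambda$ be given by Proposition \ref{el}. Since $|t|\le1$, \eqref{size} with $k\le1$ shows that Lemma \ref{weyl} applies to $g_t$, with $K$ independent of $p$. Thus $\lambda_{p-d}(g_t)\ge(1-Cp^{-a})\lambda_p(g)$, and \eqref{el1} gives
\begin{equation}\label{small}
|t|\le Cp^{-a/2}\le C\ell^{m+n+2},\qquad \lambda\sim\lambda_p(g)\sim cp^{2/n}.
\end{equation}
By \eqref{size}, $g_t\to g$ in $\mathcal C^m$ as $p\to\infty$. It remains to estimate $D(g_t,u)$.

We have $\partial_{t_i}e^{A_t}=A_i+O(|t|)$ pointwise, and $\int_M|du|_g^2\le C\lambda$. So \eqref{el2} yields
\[
\left|\int_M\chi_j\langle E_{jk}du,du\rangle_g\right|\le C\lambda\ell^{-1}|t| .
\]
Any trace-free symmetric $A$ is uniformly within $C\ell\|A\|_{\mathcal C^1}$ of a combination of the $\chi_jE_{jk}$ with coefficients bounded by $\|A\|_{\mathcal C^0}$. Therefore, by \eqref{small},
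\begin{equation}\label{tracefree}
\left|\int_M\langle A\,du,du\rangle_g\right|\le C\lambda\big(\ell+\ell^{-n-1}|t|\big)\|A\|_{\mathcal C^1}\le C\lambda\ell\|A\|_{\mathcal C^1}.
\end{equation}

Let $f$ be smooth with mean zero, and solve $\Delta_{g_t}\varphi=f$ with $\varphi$ of mean zero. Since $g_t$ is $\mathcal C^3$-close to $g$, the Schauder estimates give $\|\varphi\|_{\mathcal C^3}\le C\|f\|_{\mathcal C^2}$. Use $g_t$ to regard the trace-free $g_t$-Hessian of $\varphi$ as a quadratic form on covectors. It differs from its $g$-trace-free part by $O(|t|\,\|f\|_{\mathcal C^2})$. Lemma \ref{bianchi} for $g_t$, together with \eqref{tracefree}, now gives
\[
\left|\int_Mfu^2\right|\le C(\ell+|t|+\lambda^{-1})\|f\|_{\mathcal C^2}\le C\ell\|f\|_{\mathcal C^2}.
\]
Finally, a $1$-Lipschitz function of mean zero is uniformly within $C\ell^{1/2}$ of a smooth function of mean zero with $\mathcal C^2$ norm at most $C\ell^{-1/2}$. Hence $D(g_t,u)\le C\ell^{1/2}\le C\lambda^{-ns/4}$.
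\end{proof}

\subsection{Proof of Theorem \ref{main}}

For $j\ge1$ let $\mathcal U_j$ be the set of metrics $g$ having a simple eigenvalue $\lambda>j$ whose eigenfunction satisfies $D(g,u)<\rho(\lambda)$. Simple eigenvalues and their eigenfunctions depend continuously on the metric, and $D$ is continuous in $g$ and in $u\in L^2$. So $\mathcal U_j$ is open.

Each $\mathcal C^\infty$-neighbourhood of a metric contains a $\mathcal C^m$-ball for some $m\ge3$. Since $\rho$ is a gauge, $C\lambda^{-\gamma}<\rho(\lambda)$ for large $\lambda$. By Proposition \ref{dense} the ball therefore contains a metric with an eigenfunction for which $\lambda>j$ and $D<\rho(\lambda)$. By Lemma \ref{split} we may make the eigenvalue simple while preserving these strict inequalities. So $\mathcal U_j$ is dense, and every metric in $\bigcap_j\mathcal U_j$ has the required property. \qed

\section{Phase space on surfaces}\label{sect-surface}

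In this section $n=2$. We identify the unit tangent and cotangent bundles, and denote them by $SM$. Let $\phi_t$ be the geodesic flow, $X$ its generator and $\alpha$ the contact form. Let $V$ generate rotation in the fibres; it is defined up to sign if $M$ is not oriented. Let $U\subseteq SM$ be the open invariant set of vectors whose geodesic contains a pair of conjugate points.

\subsection{Preliminaries from dynamics}

\begin{lemma}\label{sturm}
Let $\xi$ be a nonzero covector at a point of $U$, with $\xi(X)=0$, and let $\xi_t$ be its transport by the flow. Then $\xi_t(V)$ changes sign.
\end{lemma}

\begin{proof}
Put $H=[V,X]$. Then $(X,H,V)$ is a frame, and $[X,H]=K_gV$, where $K_g$ is the Gauss curvature. So $y=\xi_t(V)$ satisfies $y'=-\xi_t(H)$ and $y''+K_gy=0$, and is not identically zero. By Sturm's separation theorem it has a zero, which is necessarily simple.
\end{proof}

We use two standard facts. A generic metric is \emph{bumpy}: all its closed geodesics, including iterates, are nondegenerate \cite{ano}. And a given closed geodesic can be made nondegenerate by a $\mathcal C^\infty$-small change of metric for which it remains a geodesic \cite{kt}.

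\begin{proposition}\label{nonint}
For a generic metric, every smooth flow-invariant function $I:U\to\R$ is locally constant.
\end{proposition}

\begin{proof}
Identify the unit cotangent bundles of all metrics radially, and fix a countable base of open sets which is closed under finite unions. For $W$ in this base, let $\mathcal O_W$ be the open set of metrics having a nondegenerate closed orbit which meets $W$. A generic $g$ is bumpy and lies on the boundary of no $\mathcal O_W$.

Take such a $g$, and suppose that the open invariant set $O=\{dI\ne0\}$ is nonempty. It contains no closed orbit, since $dI$ would be fixed by the linearized return map. We will find metrics $g_\eps\to g$ with closed orbits in a fixed compact subset of $O$. Then $g\in\overline{\mathcal O_W}$ for some $W\subseteq O$, hence $g\in\mathcal O_W$, a contradiction.

\emph{Step 1: invariant tori.} Define $Y$ on $O$ by $\alpha(Y)=0$ and $\iota_Yd\alpha=dI$, and let $\psi_s$ be its local flow. The fields $X$ and $Y$ commute, and span the tangent planes of the level sets of $I$. Let $z\in O$ be recurrent. Then $\phi_{T_j}z=\psi_{s_j}z$ for some $T_j\to\infty$ and $s_j\to0$, and $s_j\ne0$ because the orbit is not closed.

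The flow $\psi_s$ exists for a uniform time along the $X$-orbit of $z$, and the $Y$-orbit of $z$ returns to that orbit at times $\pm s_j$. So the $Y$-orbit is complete, and $z$ lies on an orbit of a locally free $\R^2$-action. Its stabilizer contains the vectors $(T_j,-s_j)$, which are not all collinear. The orbit is therefore a torus.

As in the Liouville--Arnold theorem, a neighbourhood of this torus has coordinates $(I,x_1,x_2)\in J\times(\R/\mathbb Z)^2$, with $J$ an open interval, in which $X=\omega_1(I)\partial_1+\omega_2(I)\partial_2$. There are no closed orbits, so we may take $\omega_1>0$, and $\beta=\omega_2/\omega_1$ is irrational and hence constant. Put $\zeta=dx_2-\beta\,dx_1$. The invariant forms $d\alpha$ and $dI\wedge\zeta$ have the same kernel, so their ratio is invariant and thus a function of $I$. After reparametrizing $I$ we may assume
\[
d\alpha=dI\wedge\zeta .
\]
The form $\alpha-I\zeta$ is closed and equals $1$ on $X$. Averaging over each torus gives $\omega_1(c_1+\beta c_2)=1$, where $c_1,c_2$ are its periods. So $\omega_1$ is constant, and the Liouville measure is a constant multiple of $dI\,dx_1\,dx_2$.

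\emph{Step 2: choice of perturbation.} For $h\in\mathcal C^\infty(M)$, lifted to $SM$, let $\bar h(I)$ be its mean over the torus at level $I$. We claim that some $\bar h$ is not affine. Otherwise, for each $\chi\in\mathcal C_c^\infty(J)$, the function $\chi''(I)$, extended by zero, is orthogonal to every $h$, and so has integral zero over every fibre $S_xM$. Thus $I$ pushes arc length on $S_xM\cap(J\times(\R/\mathbb Z)^2)$ forward to a measure with affine density. But by Lemma \ref{sturm}, applied to $dI$, there is a point $v$ of the neighbourhood at which $VI=0$. For the fibre through $v$, the push-forward gives mass at least $c\sqrt\delta$ to $[I(v)-\delta,I(v)+\delta]$ for all small $\delta$. This contradiction proves the claim.

Fix such an $h$, and put $g_\eps=e^{2\eps h}g$. Its contact form is $\alpha_\eps=e^{\eps h}\alpha$. Its orbits are, up to parametrization, those of $X+\eps Z$, where
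\[
\alpha(Z)=0,\qquad\iota_Zd\alpha=dh-(Xh)\alpha .
\]
Evaluating on $\partial_I$ gives $\zeta(Z)=-\partial_Ih+(Xh)\alpha(\partial_I)$. Since $X$ commutes with $\partial_I$, the function $\alpha(\partial_I)$ is invariant, and so $\zeta(Z)$ has mean $-\bar h'(I)$ on each torus.

\emph{Step 3: a closed orbit.} The return map of $X+\eps Z$ to $\{x_1=0\}$ has, locally uniformly in $\mathcal C^1$, the form
\[
R_\eps(I,x)=(I,x+\beta)+\eps G(I,x)+O(\eps^2).
\]
By Step 2, the second component of $G$ has $x$-mean $\tau(I)=-\bar h'(I)/\omega_1$, which is not constant. Choose $I_0$ with $\tau(I_0)\tau'(I_0)\ne0$. Choose integers $q\to\infty$ and $q'$ with $q\beta-q'\to0$, and define $\eps$ by $q\eps\tau(I_0)=q'-q\beta$. Then $\eps\neq0$ and $q\eps\to0$. As $R_0$ is a translation,
\[
R_\eps^q(I,x)=(I,x+q\beta)+\eps\sum_{j=0}^{q-1}G(I,x+j\beta)+O(q^2\eps^2)
\]
in $\mathcal C^1$ near $\{I=I_0\}$. By unique ergodicity of the irrational rotation, the second component of $(q\eps)^{-1}[R^q_\eps(I,x)-(I,x+q')]$ converges in $\mathcal C^1$ to $\tau(I)-\tau(I_0)$.

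We finish with a classical argument of Poincar\'e and Birkhoff. For large $q$ this component vanishes on a graph $\Gamma=\{I=I(x)\}$ close to $\{I=I_0\}$, so that $R_\eps^q$ moves the points of $\Gamma$ only in the $I$-direction. The form $\alpha_\eps$ has the same integral over $\Gamma$ and $R_\eps^q(\Gamma)$, and $d\alpha_\eps$ is an area form on the section. Hence the two graphs meet. A point of intersection is fixed by $R^q_\eps$, and gives the required closed orbit.
\end{proof}

\subsection{Invariant measures with uniform projection}

\begin{proposition}\label{rigid}
Suppose that either
\begin{enumerate}
\item[(i)] $U\ne\emptyset$, and every smooth invariant function on $U$ is locally constant; or
\item[(ii)] the flow has positive entropy for the Liouville measure.
\end{enumerate}
Let $\nu$ be a probability measure on $SM$, invariant under the flow and under $v\mapsto-v$, whose projection to $M$ is normalized area. Then $\nu$ is the normalized Liouville measure.
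\end{proposition}

\begin{proof}
Assume first that $M$ is oriented. Write $\nu$ as a distribution $f$ times the normalized Liouville measure, and decompose $f=\sum_kf_k$ with $Vf_k=ikf_k$. By hypothesis $f_0=1$, the odd modes vanish, and $Xf=0$. In isothermal coordinates $g=e^{2\sigma}|dz|^2$, with fibre angle $\theta$, we have $X=\eta_++\eta_-$, where
\[
\eta_+=e^{-\sigma+i\theta}(\partial_z+i\sigma_z\partial_\theta),\qquad\eta_-=\overline{\eta_+}.
\]
These fields are globally defined, and shift the mode by $\pm1$. Thus
\begin{equation}\label{rec}
\eta_+f_{k-1}+\eta_-f_{k+1}=0 .
\end{equation}
On the $k$-th mode, $\eta_-$ is the Cauchy--Riemann operator for differentials of degree $k$. By induction, $f_k$ is smooth for all $k\ge0$.

Suppose that $f\ne1$, and let $k_0>0$ be least with $f_{k_0}\ne0$. By \eqref{rec}, $f_{k_0}$ is a nonzero holomorphic differential. In particular it vanishes on only finitely many fibres.

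For $v\in SM$ and $|w|<1$ put
\[
\Phi(v,w)=1+2\sum_{k\ge1}w^kf_k(v),\qquad B=\frac{\Phi-1}{\Phi+1}=\sum_{k\ge1}w^kB_k(v).
\]
On almost every fibre, $\operatorname{Re}\Phi$ is the Poisson integral of the conditional probability measure of $\nu$. So $\operatorname{Re}\Phi>0$ and $|B|<1$. Each $B_k$ is a real polynomial in the $f_j$ and lies in the $k$-th mode, and $B_{k_0}=f_{k_0}$.

Because $f_0$ is constant and $f_1=0$, \eqref{rec} gives $(w^2\eta_++\eta_-)\Phi=0$ as a formal power series. This operator is a derivation, so it also annihilates $B$. In other words the $B_k$, with $B_k=0$ for $k\le0$, satisfy \eqref{rec}. Hence
\[
b:=\sum_{k\ge1}B_k\in L^\infty(SM)\qquad\text{satisfies}\qquad Xb=0 .
\]
On almost every fibre, $b$ is the boundary value of the bounded holomorphic function $B(v,\cdot)$, which is nonconstant because $f_{k_0}\ne0$ there. By the uniqueness theorem of F.\ and M.\ Riesz, and Fubini's theorem,
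\begin{equation}\label{nonconst}
b\text{ is not constant on any set of positive measure.}
\end{equation}

In case (ii), Pesin's theorem \cite{pes} gives an ergodic component of positive measure. On it $b$ is constant almost everywhere, contradicting \eqref{nonconst}.

In case (i), consider the wave front set of $b$ \cite[Chapter 8]{hor}. It lies in $\{\xi(V)\ge0\}$, because $b$ has only positive modes. It lies in $\{\xi(X)=0\}$ and is invariant under the flow, because $Xb=0$. By Lemma \ref{sturm} it is empty over $U$. So $b$ is smooth on $U$, hence locally constant there, again contradicting \eqref{nonconst}.

If $M$ is not orientable, construct $b$ on the orientation cover. Case (ii) is unchanged. In case (i), the deck transformation takes $f_k$ to $\overline{f_k}$ and so $b$ to $\bar b$. Thus $\operatorname{Re}b$ and $(\operatorname{Im}b)^2$ descend to smooth invariant functions on $U$, and we conclude as before.
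\end{proof}

\subsection{Proof of Theorem \ref{surface}}

Let $g$ be bumpy and satisfy the conclusions of Theorem \ref{main} and Proposition \ref{nonint}, and let $(u_j)$ be the sequence given by Theorem \ref{main}. Every subsequence of $(u_j)$ has a further subsequence with a semiclassical measure $\nu$. This is a flow-invariant probability measure on $SM$ whose projection is the limit of $u_j^2\,\dVol_g$ \cite[Chapter 5]{zwo}, that is, normalized area. It is invariant under $v\mapsto-v$ because the $u_j$ are real.

If $g$ has conjugate points or positive Liouville entropy, Proposition \ref{rigid} shows that $\nu$ is the Liouville measure. Hence the whole sequence $(u_j)$ equidistributes in phase space.

Finally, every metric on the sphere or the projective plane has conjugate points. On the torus or the Klein bottle, a metric without conjugate points is flat \cite{hopf}, and so is not bumpy. \qed

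\end{document}
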